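\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Survival of Bouncing Ball States through the Avoided Crossings
of the Stadium Billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the bouncing ball states of a stadium billiard whose length changes
at a constant speed $v$. During a finite deformation, a state of wave number $k$
meets of the order of $k^2$ levels. We prove that the motion eliminates all these
avoided crossings together when $k^{-1/2}\ll|v|\ll1$. This holds for every stadium
and along every complete series with a fixed horizontal quantum number. At speeds
of order $k^{-1/2}$ we obtain the limit of the survival amplitude, which shows that
this scale is sharp. The limit is an exponential containing one universal complex
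constant, given by a convergent series. The same constant fixes the shift and the
width of the states in the static spectrum, after averaging over the length.
\end{abstract}

\maketitle

\centerline{PACS numbers: 05.45.Mt, 03.65.Sq}
\medskip

Localized states in classically ergodic systems have been much easier to observe
than to establish. By Shnirelman's theorem \cite{shn}, almost all eigenfunctions of
the stadium billiard spread uniformly at high energy. Computations nevertheless show
scars of unstable orbits \cite{hel} and the stronger bouncing ball ({\bf b.b}) states
\cite{mcd}. Semiclassical arguments for the persistence of the latter were given by
O'Connor and Heller \cite{oco} and by Tanner \cite{tan}.

The rigorous results on {\bf b.b} states concern almost every shape. Hassell
\cite{has} proved that for almost every length some eigenfunctions keep a positive
mass on the {\bf b.b} orbits (see also \cite{liu}). Recently Li and Zworski
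\cite{lz} treated almost every horizontal stretching of the stadium. Along a
subsequence they found eigenfunctions fully concentrated on those orbits, and
{\bf b.b} quasimodes whose width tends to zero at an unspecified rate. The size of
the coupling to other states was studied by L\"ock, B\"acker and Ketzmerick
\cite{lbk}. Their random wave model gives a decay rate proportional to $k^{-1/2}$,
but they found it inadequate for the stadium, where the apparent exponent was close
to $-1$. For a prescribed stadium, the only guarantee of survival known to us is the
elementary quasimode estimate, which stops at times of the order of the Heisenberg
time.

Vergini and Wisniacki \cite{vw} proposed to uncover localized structures by
eliminating avoided crossings ({\bf a.c}). They removed an {\bf a.c} when a wall
moving at a given speed would cross it with Landau-Zener probability above one half.
Series of {\bf b.b} states then emerged numerically, and the authors expected the
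energy dispersion to vanish along a series with a fixed horizontal quantum number.
Consequences for energy diffusion were examined in \cite{wv}. That criterion looks
at one {\bf a.c} at a time, while the number of {\bf a.c} met in a finite deformation
grows without bound. Here {\it we determine their total effect on a {\bf b.b} state,
from the Schr\"odinger equation and with no exceptional shapes or energies.}

We set $\hbar=2\times{\rm mass}=1$. The desymmetrized stadium consists of the
rectangle $-L<x\le0$, $0<y<1$ and the quarter disk $D=\{x,y>0,\ x^2+y^2<1\}$, with
Dirichlet conditions. The radius is fixed (the area was fixed in \cite{vw}), and the
Heisenberg time is of order one. Let $e_p(y)=\sqrt2\sin\pi py$, $k=\pi n$ and
$\ep=\sqrt{2/k}$. The {\bf b.b} state $(m,n)$ is
\begin{equation}
u_m(L)=\sqrt{2/L}\,\sin(\pi mx/L)\,e_n(y)\quad(x\le0),\qquad u_m(L)=0\quad(x>0).
\end{equation}
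Its mean energy is $k^2+E_m(L)$, with $E_m=(\pi m/L)^2$. Both of our results involve
an absolute constant $\alpha$, defined in eq.~(\ref{alpha}), with $\im\alpha>0$.

{\it Fix any two different lengths $L_0,L_1>0$ and integers $j,m\ge1$. Let the length
be $L_0+vt$ until the time $T=(L_1-L_0)/v>0$, and let $\psi$ solve
$i\partial_t\psi=-\Delta\psi$ with $\psi(0)=u_m(L_0)$. If $n\to\infty$ and $v\to0$
with $\ep/v$ bounded, then}
\begin{equation}
e^{i(k^2+\pi^2m^2/L_0L_1)T}\,\langle u_j(L_1)|\psi(T)\rangle
=\delta_{jm}\exp\Big(i\alpha\,\frac{\ep}{|v|}\,|E_m(L_1)-E_m(L_0)|\Big)+o(1).
\label{main}
\end{equation}
In particular the survival probability is
\begin{equation}
\exp\Big(-\int_0^T\Gamma_m\,dt\Big)+o(1),\qquad
\Gamma_m=\frac{4\sqrt2\,\pi^2m^2\,\im\alpha}{L^3\sqrt k}.
\label{rate}
\end{equation}
Within the stated range of speeds, it tends to one if and only if
$|v|\sqrt k\to\infty$.

The second result concerns the eigenfunctions $\phi_\mu$ and eigenvalues $k_\mu^2$ of
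the static billiard. Put $b_m=-\pi m\sqrt{2/L^3}$. {\it For every bounded continuous
function $h$, as $n\to\infty$,}
\begin{equation}
\int_{L_0}^{L_1}\!dL\sum_\mu|\langle\phi_\mu|u_m\rangle|^2\,
h\Big(\frac{k_\mu^2-k^2-E_m}{\ep}\Big)\longrightarrow
\int_{L_0}^{L_1}\!dL\int_{\mathbb R}
\frac{b_m^2\im\alpha}{\pi|E+b_m^2\alpha|^2}\,h(E)\,dE .
\label{line}
\end{equation}
Thus the locally averaged line is a Lorentzian of full width $\Gamma_m$.

The proof has three steps. We first solve the diffraction problem at the junction
$(0,1)$, which defines $\alpha$. We then show that the disk lengthens the rectangle
by a complex amount close to $\ep\alpha$. Finally we solve the evolution for a
slightly complex length and return to the real one by analyticity. Complex time was
used by Shytov \cite{shy} to derive the Brundobler-Elser formula \cite{be} for
finitely many linear levels, of which eq.~(\ref{main}) is an analogue. The passage
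from a complex shape parameter to real ones appears in \cite{lz}, where it gives
averaged estimates. Below, $C$ and $c$ are positive constants independent of $n$, and
$n$ is large.

\medskip
We begin with the junction. Put $X=x/\ep$. In the Fresnel approximation, a vertical
round trip multiplies the envelope of a wave by $e^{-2iX^2}$ for $X>0$ and then
propagates it freely. This suggests an equation of the kind used for open resonators
\cite{vai}. We rotate its two half-lines of integration in opposite senses and take
the outcome as a definition; its relation to the billiard is proved in the second
step. With $\omega=e^{i\pi/4}$, the equation is
\begin{equation}
\varphi(X)=\frac{\bar\omega}{\sqrt{2\pi}}\left[
\int_{-\omega\infty}^0e^{i(X-Y)^2/2}\varphi(Y)\,dY
+\int_0^{\bar\omega\infty}e^{i(X-Y)^2/2}e^{-2iY^2}\varphi(Y)\,dY\right].
\label{fres}
\end{equation}
For $f_1(s)=\varphi(-\omega s)$ and $f_2(s)=e^{-s^2}\varphi(\bar\omega s)$, $s>0$, it
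reads
\[
f_1=Qf_1-iBf_2,\qquad f_2=Bf_1-iHf_2 .
\]
Here $Q$, $B$ and $H$ act on the half-line with kernels $q(s-t)$,
$q(s)e^{ist-t^2/2}$ and $q(s+t)$, where $q(s)=e^{-s^2/2}/\sqrt{2\pi}$.

The operator $Q$ describes a Gaussian random walk killed below zero, and we use
standard facts about such walks \cite{fel}. Let $f_0(s)$ be $s$ plus the mean
overshoot below zero of the walk started at $s$. Conditioning on the first step gives
$Qf_0=f_0$, and $f_0-s$ is bounded because the mean excess of a Gaussian over a
positive level is bounded. Put $N=\sum_{l\ge0}Q^l$. For a large constant $A$ we have
$(1-Q)(A-e^{-s})\ge ce^{-s}$, so $Ne^{-s}$ is bounded. Exactly one cyclic shift of a
closed walk of $l$ steps stays positive between its ends, so
$\langle q,Q^{l-2}q\rangle=l^{-1}(2\pi l)^{-1/2}$. Estimating by Hilbert-Schmidt
norms,
\[
\|H+BNB\|\le\frac1{\sqrt{4\pi}}+\frac{\sqrt\pi}{2}\langle q,Nq\rangle
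=\frac1{\sqrt{4\pi}}+\frac{\zeta(3/2)-1}{2\sqrt2}<0.9 .
\]
Hence the system is solved by
\begin{equation}
f_2=\sum_{l\ge0}[-i(H+BNB)]^lBf_0\in L^2,\qquad f_1=f_0-iNBf_2=s+O(1).
\label{series}
\end{equation}

The right side of eq.~(\ref{fres}) now defines a nonzero entire function $\varphi$.
Write $\varphi=e^{iX^2/2}G$. Then $G$ is a sum of integrals of $e^{-iXY}$ along the
two rays, and $|e^{-iXY}|\le1$ on both when $|\arg X|\le\pi/4$. The two densities are
proportional to $e^{iY^2/2}\varphi$ and $e^{-3iY^2/2}\varphi$. Differentiation of
eq.~(\ref{fres}) shows that they and their derivatives have Gaussian decay on their
rays. They agree to first order at $Y=0$. Integration by parts therefore gives
$G=O(|X|^{-3})$ in this sector, with a full asymptotic expansion in $1/X$. We define
\begin{equation}
\begin{gathered}
d(X)=(1-e^{-2iX^2})\varphi(X)=(e^{iX^2/2}-e^{-3iX^2/2})G(X),\\
\alpha=2\bar\omega\int_0^\infty X\,d(X)\,dX .
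\end{gathered}
\label{alpha}
\end{equation}

We need several properties of $\hat d(P)=\int_0^\infty e^{-iPX}d(X)\,dX$. Rotating
the two terms to the directions $\omega$ and $\bar\omega$ shows that $\hat d$ is
entire and $|\hat d|\le Ce^{|P|^2}$. Moreover, with $u=\re P$,
\begin{equation}
|\hat d(P)|\le C(1+|P|)^{-3}\qquad\text{if }\ |\im P|\le3/(1+|u|).
\label{decay}
\end{equation}
To see this for $u>1$, integrate along the direction $\bar\omega$ up to $u(1-i)/2$.
From there take the term $e^{iX^2/2}G$ in the direction $\omega$, through its saddle
$X=u$. For $u<-1$, integrate along $\omega$ up to $|u|(1+i)/6$, and then take
$e^{-3iX^2/2}G$ in the direction $\bar\omega$, through its saddle $X=|u|/3$. In both
cases the other term continues along the first ray and has an exponentially small
tail. On the first leg the integrand is at most $C|X|^2e^{-c|uX|}$. The second leg is
a Gaussian integral on which $G=O(|u|^{-3})$. This proves eq.~(\ref{decay}).

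Let $\hat\varphi(P)$ be the integral of $e^{-iPX}\varphi$ along the line
$\omega\mathbb R$. It converges for $\im(\omega P)>0$. Transforming eq.~(\ref{fres})
gives $\hat\varphi=e^{-iP^2/2}(\hat\varphi-\hat d)$, that is,
\begin{equation}
\hat d=(1-e^{iP^2/2})\hat\varphi .
\label{wh}
\end{equation}
It follows that $\hat d(P_l)=0$ at $P_l=\sqrt{4\pi l}$, $l\ge1$. Letting $P\to0$ along
the direction $\omega$ and using $f_1=s+O(1)$, we get $\hat d(0)=\omega/2$. Thus
$\alpha=i\hat d'(0)/\hat d(0)$.

Fourier inversion expresses $\varphi(X)$ as the integral of $e^{iPX}\hat\varphi/2\pi$
along $i+\bar\omega\mathbb R$. On that line $\hat\varphi-\hat d$, which is the sum of
the transforms along the two rays of eq.~(\ref{fres}), is $O(e^{|P|^2/6})$. So
$\hat\varphi$ has Gaussian decay there, and the inversion holds for all complex $X$.
For $X>0$ we move the line to the contour
\[
\mathcal C:\quad P=u+i/(1+|u|),\qquad u\in\mathbb R,
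\]
on which $|1-e^{iP^2/2}|\ge c$. The function $P^3e^{iPX}\hat\varphi$ is bounded on
both contours. In the two regions between them it is holomorphic and
$O(e^{C|P|^2})$. On the right this follows from the definition of $\hat\varphi$. On
the left it follows from eq.~(\ref{wh}), because
$|e^{iP^2/2}|\ge e^{|u|/(1+|u|)}$ there. These regions have opening $\pi/4$, so the
Phragm\'en-Lindel\"of theorem bounds the function and justifies the move. Also $d(X)$
is the integral of $e^{iPX}\hat d/2\pi$ along $\mathcal C$. Since
$2/(1-e^{iP^2/2})=1+i\cot(P^2/4)$, we obtain for $X>0$
\begin{equation}
\begin{gathered}
S(X):=\frac1{2\pi}\int_{\mathcal C}e^{iPX}\cot(P^2/4)\,\hat d(P)\,dP
=-i(1+e^{-2iX^2})\varphi(X),\\
d(X)\cos X^2+S(X)\sin X^2=0 .
\end{gathered}
\label{arc}
\end{equation}

We can now prove that $\im\alpha>0$. By eq.~(\ref{arc}) the product $S\bar d$ is real.
Its integral over $X>0$ is
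$(2\pi)^{-1}\int_{\mathcal C}\cot(P^2/4)\hat d(P)\overline{\hat d(\bar P)}\,dP$, and the
conjugate of this number is the same integral along $\bar{\mathcal C}$. Hence the
residues on the real axis add up to zero. The residue at $0$ is $2\im\alpha$, and
those at $P_l$ vanish. This gives
\begin{equation}
\im\alpha=\sum_{l\ge1}\frac{|\hat d(-P_l)|^2}{P_l}.
\label{optical}
\end{equation}
The two legs used for eq.~(\ref{decay}) give $\hat d(-P)=A_1(P)+e^{iP^2/6}A_2(P)$,
where $A_1$ and $A_2$ have asymptotic expansions in $1/P$ as $P\to+\infty$. By
Watson's lemma $A_1\sim\sum_\nu d^{(\nu)}(0)(i/P)^{\nu+1}$. Suppose that every term of
eq.~(\ref{optical}) vanishes. Since $e^{iP_l^2/6}=e^{2\pi il/3}$, the classes
$l\equiv0$ and $l\equiv1$ modulo $3$ force both expansions to vanish. Then the entire
function $d$ is zero, and so is $\varphi$, a contradiction.

\medskip
We turn to the second step, the exact problem in the quarter disk. For $x\le0$ write
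$z_p(x)=\int_0^1z\,e_p\,dy$ and $\kappa_p^2=k^2-\pi^2p^2$. The modes $p<n$ are open,
the modes $p>n$ are closed, and
\begin{equation}
\ep|\kappa_p|\ge2|n-p|^{1/2}.
\label{gap}
\end{equation}
We consider functions given in $D$ and, for the closed modes only, on $x<0$. Their
norm is $\|z\|^2=\int_D|z|^2+\sum_{p>n}\int_{-\infty}^0|z_p|^2$. Take such a function
$g$, a vector $\gamma\in\mathbb C^n$, and reflection coefficients $r=(r_p)_{p<n}$ with
$|r_p|\le r_*<1$. Constants may now depend on $r_*$. We look for $z$ of finite energy,
vanishing on the arc $\Sigma$ and on $y=0$, with
\begin{equation}
\begin{gathered}
(\Delta+k^2)z=g\ \text{ in }D,\qquad z_p''+\kappa_p^2z_p=g_p\quad(x<0,\ p>n),\\
z_p'(0)=-i\kappa_p\frac{1+r_p}{1-r_p}z_p(0)+\gamma_p\quad(p<n),\qquad z_n'(0)=\gamma_n .
\end{gathered}
\label{cap}
\end{equation}
The closed modes and their derivatives are matched at $x=0$. Continuing the other
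modes to $x<0$ as free solutions gives a solution in a convex domain, so $z$ is
locally in $H^2$ up to the boundary. This justifies the Rellich identities below
(compare \cite{bhw}).

Let $M(x)=\int(|z_x|^2-|z_y|^2+k^2|z|^2)\,dy$. Multiplication by $\bar z_x$ gives
\begin{equation}
\begin{gathered}
M(x_0)=\int_{\Sigma,\,x>x_0}x|\nabla z|^2-2\re\int_{D,\,x>x_0}g\bar z_x,\\
M(0)=\sum_{p\le n}\big(|z_p'(0)|^2+\kappa_p^2|z_p(0)|^2\big)
+2\re\sum_{p>n}\int_{-\infty}^0g_p\bar z_p'.
\end{gathered}
\label{mom}
\end{equation}
The imaginary part of Green's formula, together with eq.~(\ref{gap}), gives
\begin{equation}
\begin{gathered}
\mathcal F(z):=\sum_{p<n}\kappa_p|z_p(0)|^2\le C\mathcal S,\\
\mathcal S:=\|g\|\|z\|+\ep\|g\|^2+\ep|\gamma|^2+|\gamma_nz_n(0)| .
\end{gathered}
\label{flux}
\end{equation}
If $g$ and $\gamma$ vanish, then $M(0)=0$. So $\nabla z=0$ on $\Sigma$, and $z=0$ by
unique continuation. The form of problem (\ref{cap}) is coercive up to a compact term.
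By the Fredholm alternative there is always a unique solution, holomorphic in $r$.

Let $w_r$ be the solution with $g=0$, $\gamma_n=-1$ and all other $\gamma_p=0$. Its
$n$th mode is $a(r)-x$, which defines the end correction $a(r)$. The choice $r=0$
means purely outgoing waves. We claim that
\begin{equation}
a(0)=\ep\alpha+O(\ep^{3/2}|\ln\ep|^{1/2}),\qquad |a(r)|\le C\ep .
\label{end}
\end{equation}
For the proof put $\eta=(k^2-P^2/\ep^2)^{1/2}$ and
\[
W(x,y)=\frac1{2\pi}\int_{\mathcal C}e^{iPX}\hat d(P)\,\frac{\sin\eta y}{\sin\eta}\,dP .
\]
On $\mathcal C$ we have $|\re\eta|\le Ck$ and $|\im\eta^2|=k|u|/(1+|u|)$. Thus
$|\im\eta|\ge c$ for $|u|\ge1$, while $\eta=k-P^2/4+O(\ep^2)$ for $|u|\le1$. In both
cases $|\sin\eta y|+|\cos\eta y|\le C|\sin\eta|$ for $0\le y\le1$. Hence $W$ is a $C^1$
solution of the Helmholtz equation in the strip, with $|\nabla W|\le Ck$ for $x\ge0$.
It vanishes on $y=0$, and on $y=1$ for $x\le0$.

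On $\Sigma$ we write $\sin\eta y/\sin\eta=\cos\eta(1-y)-\cot\eta\,\sin\eta(1-y)$.
When $\ep^2(|P|^4+X^4)\le1$,
\[
\eta=k-P^2/4+O(\ep^2|P|^4),\qquad \eta(1-y)=X^2+O\big(\ep^2(|P|^4+X^4)\big).
\]
So the ratio always differs from $\cos X^2+\cot(P^2/4)\sin X^2$ by at most
$C\min\{1,\ep^2(|P|^4+X^4)\}$. On $\mathcal C$ we also have $|e^{iPX}|\le1$ and
$X^4|e^{iPX}|\le C|P|^4$. Equations (\ref{decay}) and (\ref{arc}) now give
\[
|W|\le C\int_{\mathcal C}|P|^{-3}\min\{1,\ep^2|P|^4\}\,|dP|\le C\ep\qquad\text{on }\Sigma .
\]

The modes of $W$ are
\[
W_p(x)=\frac{\sqrt2(-1)^p\pi p\ep^2}{2\pi}\int_{\mathcal C}
\frac{e^{iPX}\hat d(P)}{\ep^2\kappa_p^2-P^2}\,dP .
\]
For $x<0$ we close the contour below. The closed modes decay, and
$W_n=\sqrt2(-1)^n\omega(\alpha-X)$. The open mode $p=n-l$ contains an outgoing wave
$e^{-i\kappa_px}$ and an incoming wave $e^{i\kappa_px}$. The amplitude of the latter is
at most $C|\hat d(\ep\kappa_p)|/P_l$, and $\ep\kappa_p=P_l(1-l/2n)^{1/2}$. Now
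$\hat d(P_l)=0$, and Cauchy's estimate applied to eq.~(\ref{decay}) gives
$\hat d'=O(P^{-2})$ on the real axis. The incoming amplitude is therefore at most
$C\min\{\ep^2,l^{-2}\}$, and its sum over $l$ is $O(\ep)$.

Subtract the incoming waves from $W$ and multiply by $(-1)^n\bar\omega\ep/\sqrt2$. The
result $W^*$ is outgoing, its $n$th mode is $\ep\alpha-x$, and
$|W^*|\le C\ep\min\{\ep,kx\}$ on $\Sigma$. Green's formula for $W^*$ and $w_0$ gives
\[
|a(0)-\ep\alpha|^2=\Big|\int_\Sigma W^*\,\partial_\nu w_0\Big|^2
\le C\ep^4|\ln\ep|\int_\Sigma x|\nabla w_0|^2 .
\]
By eq.~(\ref{mom}) the last integral is at most $1+2k\mathcal F(w_0)$, and
$\mathcal F(w_0)=\im a(0)$. Solving this quadratic inequality proves the first part of
eq.~(\ref{end}). In general $\mathcal F(w_r)\le C\im a(r)$, and Green's formula for
$w_r$ and $w_0$ gives
$|a(r)-a(0)|^2\le C\mathcal F(w_r)\mathcal F(w_0)\le C\ep|a(r)|$. This proves the
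second part.

We shall also need the following bound for the general problem (\ref{cap}):
\begin{equation}
\|z\|^2+\sum_{p\le n}|z_p(0)|^2\le C\ep^2\big(\|g\|^2+|\gamma|^2\big).
\label{res}
\end{equation}
Let $\mathcal E=\sum_{p>n}\int_{-\infty}^0(|z_p'|^2+|\kappa_pz_p|^2)$. Multiplication
by $h(x)^2\bar z$, where $0\le h\le1$ and $h(0)=1$, gives
\begin{equation}
2\int_Dh^2|z_x|^2+\mathcal E
=\int_0^1h^2M\,dx-2\re\int_Dhh'z_x\bar z+O(\mathcal S).
\label{vir}
\end{equation}
Equations (\ref{mom}) and (\ref{flux}) bound $|M|$ and $\int_\Sigma x|\nabla z|^2$ by
$C(k\mathcal S+\|g\|\|z_x\|)$. Taking $h=1$ in eq.~(\ref{vir}), we find that these two
quantities and $\|z_x\|^2$ are at most $Ck\mathcal S$. Next let $\delta=R\ep$, with
$R\ge1$ to be fixed, and put $\mathcal A=\int_{D,\,x<2\delta}|z_x|^2$. Take $h=1$ up
to $2\delta$, decreasing linearly to zero at $3\delta$. Then
\begin{equation}
\mathcal A+\mathcal E\le C\delta k\mathcal S+\delta^{-2}\|z\|^2 .
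\label{loc}
\end{equation}
Now multiply the equation by $h^2y\bar z_y$, with $h=\min\{x/\delta,1\}$:
\[
\int_Dh^2(|z_y|^2+k^2|z|^2)=\int_\Sigma h^2y^2|\nabla z|^2+\int_Dh^2|z_x|^2
-2\re\int_D(2h'z_x+hg)\,hy\bar z_y .
\]
Absorbing $hz_y$ and using $h^2\le x/\delta$, we get
$k^2\int_Dh^2|z|^2\le8\delta^{-2}\mathcal A+Ck\mathcal S/\delta$. On $x>\ep$ we have
$h\ge1/R$. On $0<x<\ep$ we compare $z(x,y)$ with $z(x+\ep,y)$, extending $z$ by zero
across $\Sigma$. For the closed modes we use eq.~(\ref{gap}). With eq.~(\ref{loc})
this gives
\[
\|z\|^2\le C\ep^2(\mathcal A+\mathcal E)+CR^2\int_Dh^2|z|^2
\le CR^{-2}\|z\|^2+CR\ep\mathcal S,
\]
where $C$ does not depend on $R$. Fixing $R$ large, we obtain
$\|z\|^2+\sum_{p<n}|z_p(0)|^2\le C\ep\mathcal S$. For $z=w_r$ this is eq.~(\ref{res}),
by eq.~(\ref{end}). For general $z$, Green's formula gives
$z_n(0)=-\int gw_r-\sum_{p\le n}\gamma_p(w_r)_p(0)$, where the integral includes the
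closed modes. Hence $|z_n(0)|\le C\ep(\|g\|+|\gamma|)$, and eq.~(\ref{res}) follows.

\medskip
The third step is the evolution. From now on we remove the phase $e^{-ik^2t}$, so that
$\partial_t\psi=i(\Delta+k^2)\psi$. We allow a complex length
\[
L(t)=L_0+vt+\ep\xi,\qquad|\xi|\le1,\quad\im\xi\ge0 .
\]
It is defined through a smooth stretching, like the real one in \cite{has}. Let
$L_*=\min\{L_0,L_1\}/2$. Choose a smooth nonincreasing $\sigma(s)$, equal to $1$ near
$s=-L_*$ and to $0$ for $s\ge-L_*/2$. On the stadium of length $L_*$ put
$x=s-(L-L_*)\sigma(s)$, $J=\partial_sx$ and $f=J^{1/2}\psi$. The equation becomes
\begin{equation}
\partial_tf=i(\partial_sJ^{-2}\partial_s+V+\partial_y^2+k^2)f
+\tfrac12(\mu\partial_s+\partial_s\mu)f,
\label{evol}
\end{equation}
with $\mu=-v\sigma/J$ and $V=J^{-1/2}\partial_s(J^{-1}\partial_sJ^{-1/2})$. It follows
that
\[
\frac12\frac d{dt}\|f\|^2=\int\big[\im(J^{-2})|f_s|^2-\im V\,|f|^2
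-\im\mu\,\im(f_s\bar f)\big]\le C\im L\,\|f\|^2 .
\]
Indeed $\im J^{-2}\le-c|\sigma'|\im L$, $|\im\mu|\le C|\sigma'|\im L$ and
$|\im V|\le C\im L$. The generator has the fixed domain $H^2\cap H_0^1$. It differs
from the skew-adjoint generator at $\re L$ by a term of relative bound $O(\ep)$, so it
generates a semigroup with the growth just found. Kato's theorem for generators with a
common domain \cite{paz} then provides the propagator. Its norm is at most
$e^{C\ep t}$, which is bounded for $t\le T$. By Duhamel's formula it is strongly
continuous in $\xi$, and holomorphic for $\im\xi>0$. In the rectangle, integrals in $x$
are taken along the curve $x(s)$, and norms are those of $J^{1/2}\psi$.

The rectangle alone has the exact solutions $\chi_j^+$ \cite{doe}, where
\[
\chi_j^\pm=u_j(L)\,e^{\pm i(vx^2/4L-\theta_j)},\qquad
\theta_j(t)=\int_0^tE_j\,dt'=\frac{\pi^2j^2t}{L(0)L(t)} .
\]
The imaginary part of $\theta_j$ is bounded. We take $\psi(0)=\chi_m^+(0)$ and follow
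the amplitudes $c_j(t)=\int\chi_j^-\psi$, which start from $\delta_{jm}$. Put
$\mathcal L=\partial_t+i(\Delta+k^2)$, with $\partial_t$ taken at fixed $x$. If $\Theta$
lies in the domain and is holomorphic in $x$ where the curve moves, then
\begin{equation}
\frac d{dt}\int\Theta\psi=\int(\mathcal L\Theta)\psi .
\label{dual}
\end{equation}
We have $\mathcal L\chi_j^-=0$ away from $x=0$. There the derivative jumps from
$-\beta e_n$ to $0$, with $\beta=b_je^{i\theta_j}$. We shall remove this jump by means
of $w_r$.

Fix $\xi$ with $K=\im\xi>0$; constants may now depend on $K$. Choose
$r_p=e^{2i\kappa_pL}$. By eq.~(\ref{gap}), $|r_p|\le e^{-2K\sqrt{n-p}}$ whenever
$\im L\ge K\ep/2$. Write $w$ and $a(L)$ for $w_r$ and $a(r)$. The open modes of $w$ are
multiples of $e^{-i\kappa_px}-r_pe^{i\kappa_px}$, so they vanish at $x=-L$. On the curve
$|e^{-i\kappa_px}|\le1$ and $|r_pe^{i\kappa_px}|\le e^{-K\ep\kappa_p}$. Let $w^\perp$ be
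$w$ with its $n$th mode deleted in $x<0$. It is $O(\ep)$ by eq.~(\ref{res}). Each
derivative in $L$ at fixed $x$ costs a factor $C/\ep$. For the amplitudes and the
remaining part of $w$ this is Cauchy's estimate, and for $r_pe^{i\kappa_px}$ it follows
from the bound just given.

For $\nu=0,1$ we solve $(\Delta+k^2)z^\nu=\partial_L^\nu w^\perp$ in $D$ and in the modes
$p\ne n$. We require that $(z^\nu_n)'(0)=0$, that the closed modes decay, and that the
open modes vanish at $-L$. In an open mode the source has the form
$g^-e^{-i\kappa_px}+g^+r_pe^{i\kappa_px}$, and a particular solution is
\[
(x+L)\big(g^+r_pe^{i\kappa_px}-g^-e^{-i\kappa_px}\big)/2i\kappa_p .
\]
The problem thus reduces to eq.~(\ref{cap}) with $\|g\|+|\gamma|\le C\ep^{1-\nu}$.
Equations (\ref{gap}) and (\ref{res}) give $z^\nu=O(\ep^{2-\nu})$, and as before
$\partial_Lz^\nu=O(\ep^{1-\nu})$. The same bounds hold for $z^\nu_n(0)$.

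Let $\rho(x)$ be a fixed smooth cutoff on $x\le0$, equal to $1$ near $0$ and supported
in $x>-L_*/2$. For $z=w,z^0,z^1$ we define $\tilde z$ by leaving $z$ unchanged in $D$
and in the open modes, multiplying the closed modes by $\rho$, and taking $z_n(0)\rho$
as the $n$th mode. The closed modes have the form $(A+A'x)e^{|\kappa_p|x}$, so their
commutators with $\rho$ are $O(e^{-c/\ep})$. The function
\[
\Theta=\chi_j^-+\beta\tilde w+i\dot\beta\tilde z^0+iv\beta\tilde z^1=\chi_j^-+O(\ep)
\]
satisfies the Dirichlet conditions and has no jump in value or derivative. In
$\mathcal L\Theta$ the terms $\dot\beta w^\perp+v\beta\partial_Lw^\perp$ are cancelled
by the last two corrections. The time derivatives of those corrections, and the terms
produced by their $n$th modes, are $O((\ep+|v|)^2)$. Since
$\dot\beta=(iE_j+O(v))\beta$, we are left with
\begin{equation}
\mathcal L\Theta=\beta\big[ia(L)(E_j\rho+\rho'')+va'(L)\rho\big]e_n\mathbf 1_{x<0}
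+O\big((\ep+|v|)^2\big).
\label{resid}
\end{equation}

Put $\ell=\re L$, and let $(h)_l$ be the coefficient of $h(x)e_n$ along $u_l(\ell)$. We
expand $\rho$ and $\rho''$ in this orthonormal basis. In the coordinate $s$, $u_l(\ell)$
differs from $e^{-i\theta_l}\chi_l^-$ by $O(\ep+|v|)$ for fixed $l$. Equations
(\ref{dual}) and (\ref{resid}) become
\begin{equation}
\frac d{dt}\big[c_j+O(\ep)\big]=b_j\sum_{l\le\Lambda}e^{i(\theta_j-\theta_l)}
\big[ia\,(E_j\rho+\rho'')_l+va'\,(\rho)_l\big]c_l+(\ep+|v|)\,\mathcal R_\Lambda .
\label{ode}
\end{equation}
Here $b_j$ and $E_j$ are evaluated at $\ell$, and $\mathcal R_\Lambda$ tends to zero
uniformly in $t$ when first $n\to\infty$ and then $\Lambda\to\infty$. Two integrations
by parts give $(E_j\rho+\rho'')_j=b_j$.

The function $a(L)$ oscillates because of the waves that return from the wall. By
eq.~(\ref{end}), $a(r)/\ep$ is holomorphic and bounded on every polydisk
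$\max|r_p|\le r_*<1$, uniformly in $n$. The Schwarz lemma makes it uniformly Lipschitz
in the maximum norm on smaller polydisks. We may therefore set $r_p=0$ for all but a
bounded number of modes next to $n$, with an error as small as we like. We may then
truncate the Taylor series in the remaining variables, by Cauchy's estimates. So, for
any $\delta>0$ and $\im L\ge K\ep/2$,
\begin{equation}
a(L)/\ep=a(0)/\ep+\sum_\nu A_\nu e^{i\Omega_\nu L/\ep}+O(\delta),\qquad\Omega_\nu\ge1 .
\label{trig}
\end{equation}
The number of terms, the $A_\nu$ and the $\Omega_\nu$ are bounded in terms of $\delta$
and $K$. On $\im L=K\ep$ the formula may be differentiated to give $a'(L)$, again with
error $O(\delta)$.

It suffices to prove eq.~(\ref{main}) along subsequences on which $\ep/v$ has a limit
$\lambda$. We use $\ell$ as the independent variable. By eq.~(\ref{resid}) each $c_j$
is uniformly Lipschitz in $\ell$, up to $O(\ep)$. So we may assume that each $c_j$
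converges uniformly. For $l=j$, eqs.~(\ref{trig}) and (\ref{end}) show that $a/\ep$
tends weakly to $\alpha$ and $a'$ tends weakly to zero. For $l\ne j$, the factor
$e^{i(\theta_j-\theta_l)}$ is $\exp[-i\pi^2(j^2-l^2)/v\ell]$ times a function bounded
in $C^1$. This phase has second derivative of size at least $c/|v|$, whatever linear
phase from eq.~(\ref{trig}) is added. By van der Corput's lemma the integral of each
such term over an interval is $O(|v|^{1/2})$, so these coefficients tend weakly to
zero. The integrated form of eq.~(\ref{ode}) therefore has the limit
$dc_j/d\ell=i\lambda\alpha b_j^2c_j$. As $b_j^2=-dE_j/d\ell$,
\begin{equation}
F_n(\xi):=c_j(T)\longrightarrow
F_*:=\delta_{jm}\,e^{i\lambda\alpha[E_m(L_0)-E_m(L_1)]}\qquad(\im\xi>0).
\label{cplx}
\end{equation}

We now return to the real length. The functions $F_n$ are holomorphic in the half-disk,
continuous up to its boundary and uniformly bounded. For a smooth $h$ supported in
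$|\xi|<1$, Stokes' formula gives $\int_{-1}^1F_nh\,d\xi=2i\iint F_n\bar\partial h$. By
eq.~(\ref{cplx}) and dominated convergence, $F_n$ tends weakly to $F_*$ on the real
segment.

The motion of the wall turns this average into a statement at $\xi=0$. A real $\xi$ only
shifts the initial and final times by the bounded amount $\ep\xi/v$, within one and the
same unitary evolution $\mathcal U$. Apart from a phase, the states $\chi_m^+(0)$ and
$\chi_j^+(T)$ can be approximated, uniformly in $\xi$ and large $n$, by functions
$h(x)e_n$ with $h$ smooth and supported strictly inside the corresponding rectangle.
While the wall stays away from that support, Duhamel's formula gives
\[
\|\mathcal U(t,t')\,he_n-he_n\|\le|t-t'|\,\|h''\| .
\]
The phase $\theta_j(T)$ has $\xi$-derivative $O(\ep T)=O(1)$. Hence $F_n(\xi)-F_n(0)$
is uniformly small for small real $\xi$ and large $n$. With the weak convergence this
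gives $F_n(0)\to F_*$. At $\xi=0$ the factors $e^{\pm ivx^2/4L}$ are $1+O(v)$, and
$\theta_m(T)=\pi^2m^2T/L_0L_1$. This completes the proof of eq.~(\ref{main}).

The static result follows from the same equations with $v=0$, $L=\ell+i\ep$ and
$t=\tau/\ep$, for bounded $\tau\ge0$. Now $a(L)$ does not depend on time, and the terms
$l\ne j$ of eq.~(\ref{ode}) oscillate in $\tau$ with frequencies of order $1/\ep$.
Arguing along subsequences on which $\ell$ and $a/\ep$ converge, we obtain, uniformly
in $\ell$,
\[
c_m=\exp\big[ib_m^2\tau\,a(L)/\ep\big]+o(1).
\]
Insert eq.~(\ref{trig}) and expand the exponential of the oscillating sum. Every
nonconstant term has frequency at least $1/\ep$. Hence
$\int c_m\,d\ell\to\int e^{ib_m^2\alpha\tau}d\ell$. Since $c_m$ is holomorphic in $L$
and bounded for $0\le\im L\le\ep$, moving the segment of integration to the real axis
changes the integral by $O(\ep)$. For real $L$,
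\[
c_m=\sum_\mu|\langle\phi_\mu|u_m\rangle|^2e^{-i\tau(k_\mu^2-k^2-E_m)/\ep},
\]
while $e^{ib_m^2\alpha\tau}$ is the Fourier transform of the Lorentzian in
eq.~(\ref{line}). Negative $\tau$ follow by conjugation, and L\'evy's continuity
theorem proves eq.~(\ref{line}).

\medskip
By Weyl's law, about $k^2|L_1-L_0|/4\pi$ levels pass through the line $k^2+E_m(L)$
during the deformation. Equation (\ref{main}) shows that for $k^{-1/2}\ll|v|\ll1$ the
state follows that line through all of them. For {\bf b.b} states, the elimination of
{\bf a.c} proposed in \cite{vw} is therefore asymptotically exact in this range. At
speeds of order $k^{-1/2}$ the accumulated loss becomes finite, and the state lives for
a number of Heisenberg times of order $\sqrt k$. Equation (\ref{line}) gives the
narrowing expected in \cite{vw}, measured by the width of the averaged line. Its
asymptotic exponent is $-1/2$, with a prefactor set by diffraction at the junction, so
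the steeper decrease seen in \cite{lbk} cannot persist for this width.

Finally, we point out the limits of these results. The horizontal quantum number is
fixed, and speeds much smaller than $k^{-1/2}$ are not covered. We make no statement
about scars of unstable orbits. The existence of individual {\bf b.b} eigenfunctions in
a prescribed static stadium is also not decided, because it is the motion of the wall
that removes the exceptional lengths from eq.~(\ref{main}).

\end{document}
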